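\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Clop}{\operatorname{Clop}}

\begin{document}

\title[]{The isomorphic structure of injective Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\lambda$-injective Banach lattice is lattice isomorphic to a $1$-injective one. This settles the classification problem first studied by Lindenstrauss and Tzafriri. The constant of isomorphism is bounded by a polynomial in $\lambda$, and it tends to $1$ as $\lambda\to1$. The proof uses the strong Nakano property to remove the singular part of certain positive operators. As an application, injective Banach function spaces are described in terms of conditional expectations.
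\end{abstract}

\subjclass[2020]{46B42, 46M10, 47B65}

\keywords{Banach lattice; Injective Banach lattice; Strong Nakano property; Positive projection}

\maketitle

\section{Introduction and preliminaries}

A positive functional on a sublattice of a Banach lattice always has a positive extension with the same norm, and one may ask which Banach lattices can replace the scalar field in this statement. Given $\lambda\geq1$, a Banach lattice $X$ is called \textit{$\lambda$-injective} if, whenever $Y_0$ is a closed sublattice of a Banach lattice $Y$, each positive operator $T:Y_0\rightarrow X$ has a positive extension $\widetilde T:Y\rightarrow X$ with $\|\widetilde T\|\leq\lambda\|T\|$:
$$
\xymatrix{Y\ar@{-->}[rd]^{\widetilde{T}}&\\
     Y_0\ar[r]^{T}\ar@{^{(}->}[u]& X}
$$
Extension of lattice homomorphisms leads to a quite different theory, for which see \cite{AT}.

The case $\lambda=1$ is well understood. H. P. Lotz \cite{Lotz} showed that AL-spaces, Dedekind complete $C(K)$ spaces and their $\ell_\infty$-sums are $1$-injective. Geometric characterizations and a representation of all $1$-injective Banach lattices were then obtained by D. I. Cartwright \cite{Car} and R. Haydon \cite{Hay}. In the formulation of A. G. Kusraev \cite{Ku15}, the norm of such a lattice is given by
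\begin{equation}\label{eq:model}
\|x\|_\Phi=\|\Phi(|x|)\|_\infty,
\end{equation}
where $\Phi$ is a strictly positive, order continuous and interval preserving operator with values in a Dedekind complete $C(K)$ space. The mixed norm space $L_\infty(L_1)$ is a typical example.

Any Banach lattice which is lattice isomorphic to a $1$-injective one is $\lambda$-injective for some $\lambda$. The isomorphic classification problem asks for the converse: \textit{is every $\lambda$-injective Banach lattice lattice isomorphic to a $1$-injective Banach lattice?} It goes back to J. Lindenstrauss and L. Tzafriri \cite{LT81}. Working in the discrete setting, they proved that a finite dimensional $\lambda$-injective lattice is lattice isomorphic to a space $(\bigoplus_j\ell_1^{n_j})_{\ell_\infty}$, with a constant which depends only on $\lambda$. Later, P. J. Mangheni \cite{Man} showed that a $\lambda$-injective Banach lattice with order continuous norm is lattice isomorphic to an AL-space. The general question has been recorded as open by Kusraev (see \cite{Ku14} and \cite[Chapter 5]{KK}), and we know of no further progress on it. Here we answer it in the affirmative, with no additional hypothesis on the lattice.

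Our approach comes from the study of the strong Nakano property by Y. Azouzi, A. Ben Rjeb and P. Tradacete \cite{ABT}. Recall that $X$ has the \textit{$\lambda$-strong Nakano property} if each upwards directed norm bounded set $A\subset X_+$ admits an upper bound of norm at most $\lambda\sup_{a\in A}\|a\|$; the prefix is omitted when $\lambda=1$. In \cite[Section 4]{ABT}, which develops an argument of A. Avil\'es, J. Rodr\'iguez and P. Tradacete \cite[Theorem 4.11]{ART}, this property is established for certain free Banach lattices in two steps. A possibly discontinuous function is first majorized by one which is built from a linear functional, obtained from the Hahn--Banach theorem. It is then shown that the singular part of this functional can be thrown away. We will carry out these two steps for operators with values in $C(K)$, in order to produce the operator $\Phi$ of \eqref{eq:model}. In our setting the $\lambda$-strong Nakano property is the hypothesis, and it is what makes the singular part negligible.

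Let us describe the contents of the paper. Section \ref{s:basic} relates injectivity to the strong Nakano property, and recalls why norms of the form \eqref{eq:model} are $1$-injective. The two steps above are carried out in Section \ref{s:singular}. In Section \ref{s:stone}, a positive projection onto $X$ is used to define a closed relation on the Stone space of $X$, which is an approximate substitute for the partition of the atoms of $\ell_\infty(\ell_1)$ into copies of $\ell_1$. In Section \ref{s:renorming} this relation is replaced by an equivalence relation, and the main result follows (Theorem \ref{t:main}): every $\lambda$-injective Banach lattice is lattice isomorphic to a $1$-injective one with constant at most $2^{33}\lambda^{35}$, and with constant $1+O(\sqrt{\lambda-1})$ as $\lambda\to1$. We finish with applications to ranges of positive projections and to function spaces.

All Banach lattices are real and non-zero. Standard facts about them and about positive operators can be found in \cite{AB,M-N,Sch}.

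\section{Basic facts}\label{s:basic}

Given a Banach lattice $X$, let
$$
I=\{x^*\in X^*_+:\|x^*\|\leq1\}.
$$
For $x^*\in I$, the seminorm $x\mapsto x^*(|x|)$ gives, after taking the quotient by its kernel and completing, an AL-space $X_{x^*}$. The canonical maps $X\rightarrow X_{x^*}$ define a lattice isometric embedding
$$
J:X\rightarrow Z=\Big(\bigoplus_{x^*\in I}X_{x^*}\Big)_{\ell_\infty}
$$
(cf. \cite[Lemma 3.4]{Lotz}). If $X$ is $\lambda$-injective, then extending $J^{-1}:J(X)\rightarrow X$ we obtain a positive operator
\begin{equation}\label{eq:P}
P:Z\rightarrow X\quad\text{with}\quad PJ=id_X\quad\text{and}\quad\|P\|\leq\lambda.
\end{equation}

A Banach lattice is \textit{monotonically complete} when each upwards directed norm bounded subset of its positive cone has a supremum. The next observation follows the proofs of the stability results \cite[Propositions 2.11 and 2.14]{ABT}.

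\begin{proposition}\label{p:nakano}
A $\lambda$-injective Banach lattice $X$ is monotonically complete and has the $\lambda$-strong Nakano property. That is, each upwards directed norm bounded set $A\subset X_+$ has a supremum, and
\begin{equation}\label{eq:nakano}
\|\sup A\|\leq\lambda\sup\{\|a\|:a\in A\}.
\end{equation}
\end{proposition}

\begin{proof}
In an AL-space, increasing norm bounded nets of positive elements converge in norm to their supremum. Working coordinatewise, we see that $J(A)$ has a supremum $z\in Z$ with $\|z\|=\sup_{a\in A}\|a\|$. Then $Pz$ is an upper bound of $A$. If $y\in X$ is another one, then $Jy\geq z$, so $y\geq Pz$. Thus $\sup A=Pz$, and \eqref{eq:nakano} follows.
\end{proof}

\subsection{The Stone space and local seminorms}
A compact Hausdorff space $K$ is \textit{Stonean} if it is extremally disconnected. In this case $C(K)$ is Dedekind complete, and the Boolean algebra $\Clop(K)$ of clopen sets is complete. The supremum of a family of clopen sets will always be taken in this algebra, so it is the closure of their union. We will use the Hahn--Banach--Kantorovich theorem: a linear map from a subspace of a vector space into $C(K)$, with $K$ Stonean, which is dominated by a sublinear map $p$ defined on the whole space, has a linear extension dominated by $p$.

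Let $X$ be a Dedekind complete Banach lattice. Throughout, $\Omega$ denotes the Stone space of the Boolean algebra of band projections of $X$. This is a Stonean space, and $C(\Omega)$ is identified with the center of $X$, that is, with the space of operators which lie between two multiples of the identity. We write $fx$ for the action of $f\in C(\Omega)$ on $x\in X$. The band projections are the indicator functions $\chi_U$ with $U\in\Clop(\Omega)$, and the map $(f,x)\mapsto fx$ is order continuous in each variable.

For a closed set $F\subset\Omega$, consider the lattice seminorm
$$
\|x\|_F=\inf\{\|\chi_Ux\|:U\in\Clop(\Omega),\ F\subset U\}.
$$
It increases with $F$, and it follows from the definition that
\begin{equation}\label{eq:local}
\|x\|_{F\cup F'}\leq\|x\|_F+\|x\|_{F'},\qquad\|\chi_Ux\|_F=\|x\|_{F\cap U},
\end{equation}
for closed sets $F,F'$ and clopen $U$.

\subsection{A criterion for $1$-injectivity}
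The following proposition belongs to the isometric theory of Haydon \cite{Hay} and Kusraev \cite{Ku15}. We include a proof of the exact form that we need. It relies on the Radon--Nikod\'ym theorem of W. A. J. Luxemburg and A. R. Schep \cite{LS}: if $T$ is a positive order continuous operator between Dedekind complete vector lattices which is interval preserving (that is, $T[0,f]=[0,Tf]$ for all $f\geq0$), then every operator $S$ with $0\leq S\leq T$ is of the form $S=T\pi$ for an operator $\pi$ with $0\leq\pi\leq id$.

\begin{proposition}\label{p:criterion}
Let $X$ be a monotonically complete Banach lattice, $K$ a Stonean space and $q:\Omega\rightarrow K$ a continuous map. Let $\Phi:X\rightarrow C(K)$ be a positive order continuous operator such that
\begin{equation}\label{eq:module}
\Phi(\chi_{q^{-1}(V)}x)=\chi_V\Phi x\qquad\text{for }V\in\Clop(K),\ x\in X.
\end{equation}
If $\|x\|_\Phi=\|\Phi(|x|)\|_\infty$ is an equivalent norm on $X$, then $(X,\|\cdot\|_\Phi)$ is $1$-injective.
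\end{proposition}

\begin{proof}
By uniform approximation, $\Phi((g\circ q)x)=g\Phi x$ for every $g\in C(K)$. Define a positive map $\Lambda$ from $X$ into the Dedekind complete lattice of regular operators $L_r(C(\Omega),C(K))$ by
$$
(\Lambda x)(f)=\Phi(fx).
$$
If $\Lambda x\geq0$, then choosing $U$ with $\chi_Ux=-x^-$ we get $\Phi(x^-)=0$, so $x\geq0$. Hence $\Lambda$ is injective and its inverse is positive.

We claim that $\Lambda(X)$ is a band. For $x\in X_+$, the operator $\Lambda x$ is order continuous. It is also interval preserving. Indeed, if $f\geq0$ and $0\leq h\leq\Phi(fx)$, then, as $K$ is Stonean, there is $g\in C(K)$ with $0\leq g\leq1$ and
$$
h=g\Phi(fx)=(\Lambda x)((g\circ q)f).
$$
By the Luxemburg--Schep theorem, each operator between $0$ and $\Lambda x$ equals $\Lambda(f_0x)$ for some $f_0\in C(\Omega)$. So $\Lambda(X)$ is an ideal. If $0\leq\Lambda x_\alpha\uparrow S$, then $(x_\alpha)$ is increasing and $\|x_\alpha\|_\Phi\leq\|S1\|_\infty$. Thus $x=\sup_\alpha x_\alpha$ exists, and $S=\Lambda x$ by order continuity. This proves the claim. Let $\Pi$ be the band projection onto $\Lambda(X)$.

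Now let $Y_0$ be a closed sublattice of a Banach lattice $Y$, and let $T:Y_0\rightarrow(X,\|\cdot\|_\Phi)$ be a positive contraction. On the space of locally constant functions $u:\Omega\rightarrow Y$, consider the sublinear map
$$
p(u)=\Big\|\bigvee_{\omega\in\Omega}u(\omega)^+\Big\|\,1\in C(K).
$$
On the subspace of $Y_0$-valued functions define a linear map by
$$
B\Big(\sum_j\chi_{U_j}y_j\Big)=\Phi\Big(\sum_j\chi_{U_j}Ty_j\Big).
$$
For pairwise disjoint sets $U_j$ we have $\sum_j\chi_{U_j}Ty_j\leq T(\bigvee_jy_j^+)$, so $B\leq p$. Extend $B$ to the whole space keeping this inequality. The extension is positive, because $p(u)=0$ when $u\leq0$. For $y\in Y$ and locally constant $f:\Omega\rightarrow\mathbb R$ we have $\|B(fy)\|_\infty\leq\|f\|_\infty\|y\|$, so $f\mapsto B(fy)$ extends to an operator $S_y:C(\Omega)\rightarrow C(K)$. The map $y\mapsto S_y$ is linear and positive, and $S_y=\Lambda Ty$ for $y\in Y_0$. Therefore $\widetilde Ty=\Lambda^{-1}\Pi S_y$ defines a positive extension of $T$. It is a contraction, since
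\[
\Phi(|\widetilde Ty|)\leq\Phi(\widetilde T|y|)=(\Pi S_{|y|})(1)\leq S_{|y|}(1)\leq\|y\|\,1.\qedhere
\]
\end{proof}

\section{Singular parts and the strong Nakano property}\label{s:singular}

In this section $X$ is a Dedekind complete Banach lattice, $K$ is a Stonean space, and $F$ is a closed subset of $K\times\Omega$ with sections $F_k=\{\omega:(k,\omega)\in F\}$. We assume that the seminorms $\|\cdot\|_{F_k}$ are additive up to a constant $\alpha$, in the sense that
\begin{equation}\label{eq:additive}
\sum_{j=1}^n\|x_j\|_{F_k}\leq\alpha\Big\|\sum_{j=1}^nx_j\Big\|\qquad\text{for }k\in K,\ n\in\mathbb N,\ x_1,\dots,x_n\in X_+.
\end{equation}
The expression $\|x\|_{F_k}$ need not be linear in $x$ or continuous in $k$. The first step is to majorize it, in a suitable sense, by one which has both properties.

\begin{lemma}\label{l:majorant}
There is a positive operator $T:X\rightarrow C(K)$ with $\|T\|\leq\alpha$ such that:
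\begin{enumerate}
\item[(i)] If $x\in X_+$ and $Tx<t$ on a clopen set $V\subset K$, then $\{k\in V:\|x\|_{F_k}<t\}$ is open and dense in $V$.
\item[(ii)] If $V\subset K$ and $U\subset\Omega$ are clopen and $(V\times U)\cap F=\emptyset$, then $\chi_VT(\chi_Ux)=0$ for every $x\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in X_+$ and $k\in K$ set
$$
(Hx)(k)=\sup\Big\{\sum_{j=1}^n\|x_j\|_{F_k}:n\in\mathbb N,\ x_j\in X_+,\ \sum_{j=1}^nx_j=x\Big\}.
$$
This is the usual formula for renorming a lattice as an AL-space. We have $\|x\|_{F_k}\leq(Hx)(k)\leq\alpha\|x\|$. The map $H$ is positively homogeneous and superadditive, and it is subadditive by the Riesz decomposition property. So it extends to a positive operator $H:X\rightarrow\ell_\infty(K)$ with $\|H\|\leq\alpha$. The Hahn--Banach--Kantorovich theorem, applied to the identity of $C(K)$ and to $p(f)=(\sup f)1$, gives a positive projection $Q$ of norm one from $\ell_\infty(K)$ onto $C(K)$. Let $T=QH$.

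(i): If a clopen set contains $F_k$, then by compactness it contains $F_{k'}$ for all $k'$ near $k$. Hence the set in question is open. If it were disjoint from a non-empty clopen set $W\subset V$, we would have $Hx\geq t\chi_W$, and so $Tx\geq t\chi_W$, contrary to the assumption.

(ii): Let $x\in X_+$. For $k\in V$ we have $F_k\cap U=\emptyset$, so $\|\cdot\|_{F_k}$ vanishes on $\chi_UX$. It follows that $0\leq H(\chi_Ux)\leq\alpha\|x\|\chi_{K\setminus V}$, and applying $Q$ we get the same inequalities for $T(\chi_Ux)$.
\end{proof}

The second step is to discard the singular part of $T$. Recall that the component $\Phi$ of $T$ in the band of order continuous operators satisfies $0\leq\Phi\leq T$, and is given for $x\in X_+$ by
\begin{equation}\label{eq:component}
\Phi x=\inf\Big\{\sup_{y\in A}Ty:A\subset X_+\text{ upwards directed},\ \sup A=x\Big\},
\end{equation}
where the infimum and the suprema $\sup_{y\in A}Ty$ are taken in $C(K)$ \cite[Theorem 1.59]{AB}.

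\begin{theorem}\label{t:singular}
Suppose that $X$ is monotonically complete with the $\lambda$-strong Nakano property, and that \eqref{eq:additive} holds. Let $q:\Omega\rightarrow K$ be a continuous map such that $V\mapsto q^{-1}(V)$ preserves arbitrary suprema of clopen sets. Assume that, for some constant $\beta$,
\begin{equation}\label{eq:norming}
\|\chi_{q^{-1}(V)}x\|\leq\beta\sup_{k\in V}\|x\|_{F_k}\qquad\text{for }\emptyset\neq V\in\Clop(K),\ x\in X_+.
\end{equation}
Then there is a positive order continuous operator $\Phi:X\rightarrow C(K)$ with $\|\Phi\|\leq\alpha$ such that, for clopen sets $V\subset K$ and $U\subset\Omega$:
\begin{enumerate}
\item[(i)] $\|\chi_{q^{-1}(V)}x\|\leq\lambda^3\beta\,\|\chi_V\Phi x\|_\infty$ for every $x\in X_+$.
\item[(ii)] If $(V\times U)\cap F=\emptyset$, then $\chi_V\Phi(\chi_Ux)=0$ for every $x\in X$.
\end{enumerate}
\end{theorem}

\begin{proof}
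Let $T$ be as in Lemma \ref{l:majorant} and let $\Phi$ be its order continuous component. As $0\leq\Phi\leq T$, only (i) needs a proof. Fix $x\in X_+$, a clopen set $V\subset K$ and $t>\|\chi_V\Phi x\|_\infty$.

Let $\mathcal W$ be the family of clopen sets $W\subset V$ for which there is an upwards directed set $A\subset X_+$ with $\sup A=x$, such that $Ty<t$ on $W$ for every $y\in A$. This family is closed under finite unions: if $A$ works for $W$ and $A'$ works for $W'$, then $\{y\wedge y':y\in A,\,y'\in A'\}$ works for $W\cup W'$.

Moreover, $\sup\mathcal W=V$. Otherwise, some non-empty clopen set $V_0\subset V$ is disjoint from all members of $\mathcal W$. For each $A$ as in \eqref{eq:component}, the continuous function $\sup_{y\in A}Ty$ must then be at least $t$ at every point of $V_0$, since a point of $V_0$ where it is smaller would have a neighborhood in $\mathcal W$. Hence $\Phi x\geq t\chi_{V_0}$, which contradicts the choice of $t$.

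We now apply \eqref{eq:nakano} three times. Take $W\in\mathcal W$, a corresponding set $A$, and $y\in A$. By Lemma \ref{l:majorant}(i), the clopen sets $W'$ contained in $\{k\in W:\|y\|_{F_k}<t\}$ form an upwards directed family with supremum $W$. Each of them satisfies $\|\chi_{q^{-1}(W')}y\|\leq\beta t$ by \eqref{eq:norming}. Therefore
$$
\|\chi_{q^{-1}(W)}y\|\leq\lambda\beta t.
$$
Taking the supremum over $y\in A$ gives $\|\chi_{q^{-1}(W)}x\|\leq\lambda^2\beta t$. Taking the supremum over $W\in\mathcal W$ gives $\|\chi_{q^{-1}(V)}x\|\leq\lambda^3\beta t$, and (i) follows.
\end{proof}

\section{The Stone space of an injective Banach lattice}\label{s:stone}

From now on $X$ is a $\lambda$-injective Banach lattice and $P$ is as in \eqref{eq:P}. Our aim in this section is to find a closed subset of $\Omega\times\Omega$ to which Theorem \ref{t:singular} applies.

Let $L$ be the Stone--\v Cech compactification of the discrete set $I$, so that $\ell_\infty(I)=C(L)$. This algebra acts on $Z$ coordinatewise. If $a\in C(L)$ and $0\leq a\leq1$, then $0\leq P(aJx)\leq x$ for $x\in X_+$, so $x\mapsto P(aJx)$ belongs to the center of $X$. Consequently, there is a positive operator $\Gamma:C(L)\rightarrow C(\Omega)$ with $\Gamma(1)=1$ such that
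$$
\Gamma(a)x=P(aJx)\qquad\text{for }a\in C(L),\ x\in X.
$$
For each $\omega\in\Omega$, let $\nu_\omega$ be the Radon probability measure on $L$ determined by
$$
\Gamma(a)(\omega)=\int a\,d\nu_\omega.
$$
For $x\in X$, let $\delta_x\in C(L)$ be given on $I$ by $\delta_x(x^*)=x^*(x)$. Since $\|P\|\leq\lambda$, we have
\begin{equation}\label{eq:key}
\Big\|\sum_{j=1}^n\Gamma(a_j)x_j\Big\|\leq\lambda\Big\|\sum_{j=1}^na_j\delta_{x_j}\Big\|_\infty\qquad\text{for }a_j\in C(L)_+,\ x_j\in X_+.
\end{equation}

\begin{definition}
The \emph{width} of a non-empty set $F\subset\Omega$ is
$$
w(F)=\sup\{\|\nu_{\omega_1}\vee\dots\vee\nu_{\omega_n}\|:n\in\mathbb N,\ \omega_1,\dots,\omega_n\in F\}\in[1,\infty].
$$
We also set $w(\emptyset)=0$.
\end{definition}

Singletons have width $1$. If $0<w(F)<\infty$, then the measures $\nu_\omega$ with $\omega\in F$ have a supremum $\mu_F$ in the AL-space $C(L)^*$, and $\|\mu_F\|=w(F)$. By the Riesz--Kantorovich formula,
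\begin{equation}\label{eq:RK}
w(F)=\sup\Big\{\sum_{j=1}^n\Gamma(a_j)(\omega_j):n\in\mathbb N,\ \omega_j\in F,\ a_j\in C(L)_+,\ \sum_{j=1}^na_j\leq1\Big\}.
\end{equation}

\begin{lemma}\label{l:additive}
If $F\subset\Omega$ is a closed set of finite width and $x_1,\dots,x_n\in X_+$, then
$$
\sum_{j=1}^n\|x_j\|_F\leq\lambda w(F)\Big\|\sum_{j=1}^nx_j\Big\|.
$$
\end{lemma}

\begin{proof}
We may assume that $F\neq\emptyset$. Given $x\in X_+$ and $\varepsilon>0$, put $a=(\delta_x+\varepsilon)^{-1}$ and $t=\int(\delta_x+\varepsilon)\,d\mu_F$. For $\omega\in F$, Jensen's inequality gives
$$
\Gamma(a)(\omega)\geq\Big(\int(\delta_x+\varepsilon)\,d\nu_\omega\Big)^{-1}\geq\frac1t.
$$
So $\Gamma(a)\geq(t+\varepsilon)^{-1}$ on some clopen set $U\supset F$, and \eqref{eq:key} yields
$$
\|x\|_F\leq\|\chi_Ux\|\leq(t+\varepsilon)\|\Gamma(a)x\|\leq\lambda(t+\varepsilon).
$$
Letting $\varepsilon\to0$ we get $\|x\|_F\leq\lambda\int\delta_x\,d\mu_F$. The right-hand side is a linear functional of $x$ of norm at most $\lambda w(F)$, and the conclusion follows.
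\end{proof}

We now fix real numbers $b,m,\eta$ and a positive integer $N$ such that
\begin{equation}\label{eq:parameters}
b>\lambda,\qquad0<\eta\leq m\leq\frac{b-\lambda}{b-1},\qquad(N+1)m-\frac{N(N+1)}2\,\eta>\lambda b,
\end{equation}
and we write
$$
\kappa=\lambda b,\qquad\gamma=\kappa/\eta.
$$
Two admissible choices will be given in the proof of Theorem \ref{t:main}.

For a clopen set $U\subset\Omega$, define $g_U\in C(L)$ by
$$
g_U(x^*)=\sup\{x^*(x):x\in\chi_UX_+,\ \|x\|\leq1\}\qquad\text{for }x^*\in I,
$$
and let $S(U)$ be the closure in $L$ of $\{x^*\in I:g_U(x^*)>1/b\}$. Then $S(U)$ is clopen, it increases with $U$, and its intersection with $I$ is the set whose closure was taken. Also, $0\leq g_U\leq1$ on $L$, and $g_U\leq1/b$ outside $S(U)$. For $\omega\in\Omega$ and $s\in L$ put
$$
S_\omega=\bigcap\{S(U):\omega\in U\in\Clop(\Omega)\},\qquad\Omega_s=\{\omega\in\Omega:s\in S_\omega\}.
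$$
As $S_\omega$ is the intersection of a downwards directed family of closed sets, every positive Radon measure $\nu$ on $L$ satisfies
\begin{equation}\label{eq:regular}
\nu(S_\omega)=\inf\{\nu(S(U)):\omega\in U\in\Clop(\Omega)\}.
\end{equation}

\begin{lemma}\label{l:sections}
The following hold:
\begin{enumerate}
\item[(i)] $\nu_\omega(S_\omega)\geq m$ for every $\omega\in\Omega$.
\item[(ii)] $w(\Omega_s)\leq\kappa$ for every $s\in L$.
\item[(iii)] The sets $\Omega_s$ are closed, and $\|x\|\leq\frac\lambda m\sup_{s\in L}\|x\|_{\Omega_s}$ for every $x\in X_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): Let $U$ be a clopen neighborhood of $\omega$, let $\varepsilon>0$ and $a=(g_U+\varepsilon)^{-1}$. Every $x\in\chi_UX_+$ satisfies $\delta_x\leq\|x\|g_U$, so $\|\Gamma(a)x\|\leq\lambda\|x\|$ by \eqref{eq:key}. This forces $\Gamma(a)\leq\lambda$ on $U$. Indeed, otherwise $\Gamma(a)\geq\lambda'>\lambda$ on a non-empty clopen set $V\subset U$, and any non-zero $x\in\chi_VX_+$ gives a contradiction. Writing $\theta=\nu_\omega(S(U))$, we obtain
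$$
\frac{\theta}{1+\varepsilon}+\frac{1-\theta}{b^{-1}+\varepsilon}\leq\int a\,d\nu_\omega\leq\lambda.
$$
Hence $\theta+b(1-\theta)\leq\lambda$, that is, $\theta\geq(b-\lambda)/(b-1)\geq m$. It remains to use \eqref{eq:regular}.

(ii): Take $\omega_1,\dots,\omega_n\in\Omega_s$, functions $a_j\in C(L)_+$ with $\sum_ja_j\leq1$, and $0<\theta<1$. Choose clopen sets $U_j\ni\omega_j$ such that $\Gamma(a_j)\geq\theta\,\Gamma(a_j)(\omega_j)$ on $U_j$. The clopen set $\bigcap_jS(U_j)$ contains $s$, so it contains some $x^*\in I$. Thus there are $x_j\in\chi_{U_j}X_+$ with $\|x_j\|\leq1$ and $x^*(x_j)>1/b$. By \eqref{eq:key},
$$
\frac\theta b\sum_{j=1}^n\Gamma(a_j)(\omega_j)\leq x^*\Big(\sum_{j=1}^n\Gamma(a_j)x_j\Big)\leq\lambda\Big\|\sum_{j=1}^na_j\delta_{x_j}\Big\|_\infty\leq\lambda.
$$
Now let $\theta\to1$ and apply \eqref{eq:RK}.

(iii): For a finite partition $\mathcal P$ of $\Omega$ into clopen sets, let
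$$
\Omega(s,\mathcal P)=\bigcup\{U\in\mathcal P:s\in S(U)\}.
$$
For fixed $s$, these clopen sets decrease when $\mathcal P$ is refined, and their intersection is $\Omega_s$. In particular, $\Omega_s$ is closed. Let $t>\sup_s\|x\|_{\Omega_s}$. The sets
$$
\{s\in L:\|\chi_{\Omega(s,\mathcal P)}x\|<t\}
$$
are clopen, because $s\mapsto\Omega(s,\mathcal P)$ is locally constant, and they increase when $\mathcal P$ is refined. They cover $L$, since by compactness each clopen set containing $\Omega_s$ contains some $\Omega(s,\mathcal P)$. Hence one of them is all of $L$. Fix the corresponding partition $\mathcal P$. By (i),
$$
mx\leq\sum_{U\in\mathcal P}\Gamma(\chi_{S(U)})\chi_Ux,
$$
and \eqref{eq:key} gives
\[
m\|x\|\leq\lambda\sup_{x^*\in I}\sum_{U\in\mathcal P}\chi_{S(U)}(x^*)\,x^*(\chi_Ux)=\lambda\sup_{x^*\in I}x^*\big(\chi_{\Omega(x^*,\mathcal P)}x\big)\leq\lambda t.\qedhere
\]
\end{proof}

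Consider the symmetric relation
$$
R=\{(\omega,\omega')\in\Omega\times\Omega:\nu_\omega(S_{\omega'})\geq\eta\text{ and }\nu_{\omega'}(S_\omega)\geq\eta\}.
$$
We write $R(F)$ for the set of points which are related to some point of $F$. We also write $R(\omega)=R(\{\omega\})$, $R^2(F)=R(R(F))$, and so on.

\begin{proposition}\label{p:relation}
The relation $R$ is reflexive and closed. Moreover:
\begin{enumerate}
\item[(i)] $w(R(F))\leq\gamma\,w(F)$ for every $F\subset\Omega$.
\item[(ii)] $\|\chi_Ux\|\leq\frac{\lambda N}m\sup_{\omega\in U}\|x\|_{R(\omega)}$ for every non-empty clopen $U\subset\Omega$ and $x\in X_+$.
\end{enumerate}
\end{proposition}

\begin{proof}
Reflexivity follows from Lemma \ref{l:sections}(i), as $\eta\leq m$. If $\nu_\omega(S_{\omega'})<\eta$, then by \eqref{eq:regular} there is a clopen set $U\ni\omega'$ with $\Gamma(\chi_{S(U)})(\omega)<\eta$. This inequality persists on a neighborhood $V$ of $\omega$, and then $V\times U$ is disjoint from $R$. By symmetry, $R$ is closed. In particular, $R(F)$ is closed whenever $F$ is.

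(i): We may assume that $0<w(F)<\infty$. Take $\omega_1,\dots,\omega_n\in R(F)$ and $a_j\in C(L)_+$ with $\sum_ja_j\leq1$. By Lemma \ref{l:sections}(ii) and \eqref{eq:RK},
$$
\sum_{j=1}^n\chi_{S_{\omega_j}}(s)\,\Gamma(a_j)(\omega_j)\leq\kappa\qquad\text{for every }s\in L.
$$
Since $\omega_j\in R(F)$, we have $\mu_F(S_{\omega_j})\geq\eta$. Integration with respect to $\mu_F$ therefore gives $\eta\sum_j\Gamma(a_j)(\omega_j)\leq\kappa\,w(F)$, and (i) follows from \eqref{eq:RK}.

(ii): We first show that no set $\Omega_s$ contains $N+1$ pairwise unrelated points. Suppose that $\omega_1,\dots,\omega_{N+1}$ are such points. Each of the $N(N+1)/2$ pairs of indices can be ordered as $(j,l)$ so that $\nu_{\omega_j}(S_{\omega_l})<\eta$. Let $B_j$ be obtained from $S_{\omega_j}$ by removing the sets $S_{\omega_l}$ for which $(j,l)$ is one of the chosen ordered pairs. The Borel sets $B_j$ are pairwise disjoint, so
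$$
\kappa\geq w(\Omega_s)\geq\sum_{j=1}^{N+1}\nu_{\omega_j}(B_j)\geq(N+1)m-\frac{N(N+1)}2\,\eta,
$$
which contradicts \eqref{eq:parameters}.

Taking a maximal family of pairwise unrelated points of $\Omega_s\cap U$, we see that this set is covered by at most $N$ sets $R(\omega)$ with $\omega\in U$. By \eqref{eq:local},
$$
\|\chi_Ux\|_{\Omega_s}\leq N\sup_{\omega\in U}\|x\|_{R(\omega)}.
$$
To conclude, apply Lemma \ref{l:sections}(iii) to $\chi_Ux$.
\end{proof}

\section{Renorming of injective Banach lattices}\label{s:renorming}

We keep the notation of the previous section. The relation $R$ has two defects: it need not be transitive, and the map $U\mapsto R(U)$ need not respect infinite suprema of clopen sets. We deal with the second one first.

By Proposition \ref{p:nakano}, Lemma \ref{l:additive} and Proposition \ref{p:relation}, we can apply Theorem \ref{t:singular} with $K=\Omega$, $q=id_\Omega$, $F=R$, $\alpha=\lambda\gamma$ and $\beta=\lambda N/m$. This gives a positive order continuous operator $\Theta:X\rightarrow C(\Omega)$ such that
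\begin{equation}\label{eq:Theta}
\|\Theta\|\leq\lambda\gamma,\qquad\|\chi_Ux\|\leq\frac{\lambda^4N}m\|\chi_U\Theta x\|_\infty\quad\text{for }U\in\Clop(\Omega),\ x\in X_+.
\end{equation}

\begin{definition}
Two clopen sets $U,V\subset\Omega$ are \emph{separated}, written $U\perp V$, if
$$
\chi_U\Theta(\chi_Vx)=0=\chi_V\Theta(\chi_Ux)\qquad\text{for every }x\in X.
$$
\end{definition}

This relation is symmetric and passes to clopen subsets. By Theorem \ref{t:singular}(ii), we have $U\perp V$ whenever $V\cap R(U)=\emptyset$. The family of sets separated from a given $U$ is closed under finite unions because $\Theta$ is linear, and then under arbitrary suprema because $\Theta$ is order continuous. So it has a largest element, whose complement will be denoted by $r(U)$. Thus
\begin{equation}\label{eq:r}
U\perp V\iff r(U)\cap V=\emptyset\iff U\cap r(V)=\emptyset.
\end{equation}

\begin{lemma}\label{l:r}
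The map $r:\Clop(\Omega)\rightarrow\Clop(\Omega)$ preserves arbitrary suprema, and $U\subset r(U)\subset R(U)$ for every clopen set $U$.
\end{lemma}

\begin{proof}
A clopen set is separated from $\sup_\xi U_\xi$ exactly when it is separated from every $U_\xi$. By \eqref{eq:r}, this gives the first assertion. The set $W=U\setminus r(U)$ is separated from itself, so \eqref{eq:Theta}, applied to $W$ and $\chi_Wx$, shows that $\chi_Wx=0$ for all $x\in X_+$. Hence $W=\emptyset$. Finally, a point outside the closed set $R(U)$ has a clopen neighborhood $V$ disjoint from $R(U)$. Then $U\perp V$, so the point is not in $r(U)$.
\end{proof}

\begin{lemma}\label{l:counting}
Let $M=\lambda^4\kappa\gamma N/m^2$. If $U_1,\dots,U_n$ are pairwise separated clopen sets, and each of them meets a set $F\subset\Omega$, then $n\leq Mw(F)$.
\end{lemma}

\begin{proof}
We may assume that $0<w(F)<\infty$. By Lemma \ref{l:sections}(i) we have $\mu_F(S(U_j))\geq m$ for every $j$. So the locally constant function $\sum_j\chi_{S(U_j)}$ takes a value $l\geq nm/w(F)$, and it does so at some $x^*\in I$. After relabeling, $x^*\in S(U_j)$ for $j\leq l$. For these indices pick $x_j\in\chi_{U_j}X_+$ with $\|x_j\|\leq1$ and $x^*(x_j)>1/b$. Let $x=\sum_{j\leq l}x_j$ and $U=\bigcup_{j\leq l}U_j$. As the sets are pairwise separated, on each $U_j$ with $j\leq l$ we have $\Theta x=\Theta x_j\leq\lambda\gamma$. Using \eqref{eq:Theta}, we get
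$$
\frac{nm}{b\,w(F)}\leq x^*(x)\leq\|x\|=\|\chi_Ux\|\leq\frac{\lambda^5\gamma N}m,
$$
which is the required inequality.
\end{proof}

The next lemma shows that transitivity holds locally. Let us call a clopen set $D\subset\Omega$ \textit{tight} if $r(V)\cap r(V')=\emptyset$ whenever $V,V'$ are separated clopen subsets of $D$.

\begin{lemma}\label{l:tight}
Every non-empty clopen subset of $\Omega$ contains a non-empty tight set.
\end{lemma}

\begin{proof}
Suppose that this fails for $D_0$. We construct non-empty clopen sets $D_0\supset D_1\supset\cdots$ as follows. Since $D_{j-1}$ is not tight, it contains clopen sets $V_j\perp V_j'$ with $r(V_j)\cap r(V_j')\neq\emptyset$. By \eqref{eq:r}, the set
$$
D_j=V_j'\cap r^2(V_j)
$$
is non-empty. For $l>j$ we have $V_l\subset D_j\subset V_j'$, so the sets $V_j$ are pairwise separated. Given $n$, pick $\omega\in D_n$. For $j\leq n$ we have $\omega\in r^2(V_j)\subset R^2(V_j)$, so $V_j$ meets $R^2(\omega)$. The latter set has width at most $\gamma^2$ by Proposition \ref{p:relation}(i). Lemma \ref{l:counting} now gives $n\leq M\gamma^2$ for every $n$, which is impossible.
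\end{proof}

To pass from local to global we take a maximal separated family and attach every other point to it. This is the familiar construction of a partition from a maximal net; for maximal separated sets in the Borel setting, see \cite{KST}.

\begin{proposition}\label{p:quotient}
There are a Stonean space $K$ and a continuous surjection $q:\Omega\rightarrow K$ such that $V\mapsto q^{-1}(V)$ preserves arbitrary suprema of clopen sets, and:
\begin{enumerate}
\item[(i)] $w(q^{-1}(k))\leq\gamma^3$ for every $k\in K$.
\item[(ii)] $q(\Omega_s)$ has at most $M\gamma\kappa$ points for every $s\in L$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Zorn's lemma there is a maximal family $(D_\xi)$ of pairwise separated non-empty tight sets. The complement of $\sup_\xi r(D_\xi)$ is separated from every $D_\xi$, so it is empty by Lemma \ref{l:tight} and maximality. Well-order the indices and put
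$$
E_\xi=r(D_\xi)\setminus\sup_{\zeta<\xi}r(D_\zeta).
$$
These clopen sets are pairwise disjoint, and their supremum is $\Omega$.

Let $D=\sup_\xi D_\xi$ and
$$
\mathcal G=\{G\in\Clop(D):G\perp D\setminus G\}.
$$
This family contains $\emptyset$ and is closed under complements in $D$. It is also closed under arbitrary suprema: if $G=\sup_iG_i$ with $G_i\in\mathcal G$, then $D\setminus G$ is separated from each $G_i$, and hence from $G$. Define $h:\mathcal G\rightarrow\Clop(\Omega)$ by
$$
h(G)=\sup_\xi\big(E_\xi\cap r(G\cap D_\xi)\big).
$$
By Lemma \ref{l:r}, $h$ preserves arbitrary suprema and $h(G)\subset r(G)$. For $G\in\mathcal G$, the sets $r(G\cap D_\xi)$ and $r(D_\xi\setminus G)$ are disjoint, because $D_\xi$ is tight, and their union is $r(D_\xi)\supset E_\xi$. It follows that $h(D\setminus G)=\Omega\setminus h(G)$. Thus $h$ is a Boolean homomorphism, and $\mathcal A=h(\mathcal G)$ is a subalgebra of $\Clop(\Omega)$ which is closed under arbitrary suprema.

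Let $K$ be the Stone space of $\mathcal A$ and let $q:\Omega\rightarrow K$ be the canonical surjection. Then $K$ is Stonean, and $V\mapsto q^{-1}(V)$ is an isomorphism of $\Clop(K)$ onto $\mathcal A$, so it preserves suprema. Two points of $\Omega$ have the same image under $q$ exactly when they belong to the same members of $\mathcal A$.

(i): We claim that for every clopen set $U\subset\Omega$ there is $G\in\mathcal G$ with
\begin{equation}\label{eq:saturation}
U\subset h(G)\subset R^3(U).
\end{equation}
Put
$$
U_\xi=D_\xi\cap r(U),\qquad G_\xi=D_\xi\cap r(U_\xi),\qquad G=\sup_\xi G_\xi.
$$
By \eqref{eq:r} we have $U_\xi\perp D_\xi\setminus G_\xi$. As $D_\xi$ is tight, $r(U_\xi)$ is disjoint from $r(D_\xi\setminus G_\xi)$, and so $G_\xi\perp D_\xi\setminus G_\xi$. Since also $G_\xi\perp D_\zeta$ for $\zeta\neq\xi$, we get $G_\xi\in\mathcal G$. Therefore $G\in\mathcal G$. As $G\subset r^2(U)$, we have $h(G)\subset r^3(U)\subset R^3(U)$. For the other inclusion, note that
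$$
E_\xi\subset r(D_\xi)=r(U_\xi)\cup r(D_\xi\setminus r(U)),
$$
and that $r(D_\xi\setminus r(U))$ is disjoint from $U$ by \eqref{eq:r}. Because $U_\xi\subset G\cap D_\xi$, this gives
$$
U\cap E_\xi\subset E_\xi\cap r(U_\xi)\subset h(G).
$$
Taking the supremum over $\xi$ proves the claim.

Now let $\omega,\omega'\in q^{-1}(k)$. For each clopen $U\ni\omega'$, the set $h(G)$ in \eqref{eq:saturation} contains $\omega'$, and hence $\omega$. So $\omega\in R^3(U)$, that is, $U$ meets $R^3(\omega)$. As $R^3(\omega)$ is closed, it contains $\omega'$. We have shown that $q^{-1}(k)\subset R^3(\omega)$, and (i) follows from Proposition \ref{p:relation}(i).

(ii): Suppose that $q(\Omega_s)$ contains $n$ distinct points. Then there are pairwise disjoint sets $h(G_1),\dots,h(G_n)\in\mathcal A$, each of which meets $\Omega_s$. Replacing $G_j$ by $G_j\setminus\bigcup_{l<j}G_l$ does not change $h(G_j)$, so we may assume that the sets $G_j\in\mathcal G$ are pairwise disjoint. By the definition of $\mathcal G$, they are then pairwise separated. Since $h(G_j)\subset R(G_j)$, each $G_j$ meets $R(\Omega_s)$. This set has width at most $\gamma\kappa$, by Lemma \ref{l:sections}(ii) and Proposition \ref{p:relation}(i). Hence $n\leq M\gamma\kappa$ by Lemma \ref{l:counting}.
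\end{proof}

A second application of Theorem \ref{t:singular} now solves the classification problem.

\begin{theorem}\label{t:main}
Let $X$ be a $\lambda$-injective Banach lattice. There is a lattice norm $\|\cdot\|_0$ on $X$ such that $(X,\|\cdot\|_0)$ is $1$-injective and
$$
\|x\|_0\leq\|x\|\leq C(\lambda)\|x\|_0\qquad\text{for every }x\in X.
$$
Here $C(\lambda)$ depends only on $\lambda$, it satisfies $C(\lambda)\leq2^{33}\lambda^{35}$, and $C(\lambda)=1+O(\sqrt{\lambda-1})$ as $\lambda\to1$.
\end{theorem}

\begin{proof}
Let $q:\Omega\rightarrow K$ be as in Proposition \ref{p:quotient}, and let $F=\{(q(\omega),\omega):\omega\in\Omega\}$. This set is closed, and $F_k=q^{-1}(k)$. By Lemma \ref{l:additive} and Proposition \ref{p:quotient}(i), condition \eqref{eq:additive} holds with $\alpha=\lambda\gamma^3$. For $x\in X_+$ and non-empty clopen $V\subset K$, Lemma \ref{l:sections}(iii), \eqref{eq:local} and Proposition \ref{p:quotient}(ii) give
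$$
\|\chi_{q^{-1}(V)}x\|\leq\frac\lambda m\sup_{s\in L}\|x\|_{\Omega_s\cap q^{-1}(V)}\leq\frac{\lambda M\gamma\kappa}m\sup_{k\in V}\|x\|_{F_k}.
$$
So \eqref{eq:norming} holds with $\beta=\lambda M\gamma\kappa/m$.

Let $\Phi:X\rightarrow C(K)$ be the operator provided by Theorem \ref{t:singular}. Taking $V=K$ in part (i) of that theorem, we obtain
$$
\alpha^{-1}\|x\|_\Phi\leq\|x\|\leq\lambda^3\beta\,\|x\|_\Phi\qquad\text{for every }x\in X.
$$
By part (ii), for clopen $V\subset K$ the function $\Phi(\chi_{q^{-1}(V)}x)$ vanishes outside $V$, while $\Phi(\chi_{q^{-1}(K\setminus V)}x)$ vanishes on $V$. Their sum is $\Phi x$, so \eqref{eq:module} holds. By Proposition \ref{p:criterion}, $X$ is $1$-injective with the norm $\|\cdot\|_\Phi$, and hence with the norm $\|\cdot\|_0=\alpha^{-1}\|\cdot\|_\Phi$. The constant of equivalence is
\begin{equation}\label{eq:constant}
\lambda^3\alpha\beta=\frac{\lambda^9\kappa^2\gamma^5N}{m^3}=\frac{\lambda^{16}b^7N}{\eta^5m^3}.
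\end{equation}

It remains to choose the parameters. For any $\lambda\geq1$ we can take
$$
b=2\lambda,\qquad m=\frac12,\qquad\eta=\frac1{16\lambda^2},\qquad N=\lfloor8\lambda^2\rfloor.
$$
Indeed, $(b-\lambda)/(b-1)\geq1/2$ and $(N+1)(m-N\eta/2)\geq(N+1)/4>2\lambda^2$, so \eqref{eq:parameters} holds. With this choice, \eqref{eq:constant} is at most $2^{33}\lambda^{35}$.

If $\lambda=1+\varepsilon^2$ with $0<\varepsilon\leq1/10$, we take instead
$$
b=1+\varepsilon,\qquad m=1-\varepsilon,\qquad\eta=1-4\varepsilon,\qquad N=1.
$$
Now $(b-\lambda)/(b-1)=m$ and $2m-\eta=1+2\varepsilon>(1+\varepsilon^2)(1+\varepsilon)$, so \eqref{eq:parameters} holds again. In this case \eqref{eq:constant} equals
$$
\frac{(1+\varepsilon^2)^{16}(1+\varepsilon)^7}{(1-4\varepsilon)^5(1-\varepsilon)^3}=1+O(\varepsilon).
$$
Finally, for $\lambda=1$ we keep the original norm.
\end{proof}

\begin{remark}
We do not claim that the estimates for $C(\lambda)$ are optimal. Note also that, by Theorem \ref{t:main} and Proposition \ref{p:nakano}, every $\lambda$-injective Banach lattice has an equivalent lattice norm with the strong Nakano property, and in particular with the Fatou property. For general Banach lattices, the constant in the weak Fatou property cannot be removed by renorming \cite[Theorem 3.1]{ATT}.
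\end{remark}

The first consequence applies, for instance, to positive projections on $\ell_\infty(L_1)$.

\begin{corollary}
The range of a non-zero positive projection on a $1$-injective Banach lattice, with the inherited order, is order isomorphic to a $1$-injective Banach lattice.
\end{corollary}

\begin{proof}
Let $Q$ be such a projection on a $1$-injective Banach lattice $Y$. By \cite[Proposition III.11.5]{Sch}, $Q(Y)$ is a Banach lattice for the inherited order and the equivalent norm $y\mapsto\|Q|y|\|$. This norm agrees with that of $Y$ on positive elements, so a positive operator into $Q(Y)$ has the same norm when regarded as an operator into $Y$. Extending it and composing with $Q$, we see that $Q(Y)$ is $\|Q\|$-injective. Now apply Theorem \ref{t:main}.
\end{proof}

For function spaces the classification takes a concrete form. By a Banach function space over a probability space $(\Delta,\Sigma,\mu)$ we mean an order dense ideal of $L_0(\mu)$ with a complete lattice norm.

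\begin{corollary}
Let $X$ be a Banach function space over a probability space $(\Delta,\Sigma,\mu)$. The following are equivalent:
\begin{enumerate}
\item $X$ is $\lambda$-injective for some $\lambda\geq1$.
\item There are a $\sigma$-algebra $\Sigma_0\subset\Sigma$ and a strictly positive $v\in L_0(\mu)$ such that
$$
X=\big\{f\in L_0(\mu):\mathbb E\big(v|f|\mid\Sigma_0\big)\in L_\infty(\mu)\big\},
$$
and $\|\mathbb E(v|f|\mid\Sigma_0)\|_\infty$ is an equivalent norm on $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
The band projections of $X$ are the multiplications by indicator functions, so $\Clop(\Omega)$ is the measure algebra of $\mu$.

$(1)\Rightarrow(2)$: The subalgebra $\mathcal A$ in the proof of Proposition \ref{p:quotient} is closed under suprema, so it is the measure algebra of some $\sigma$-algebra $\Sigma_0\subset\Sigma$. Thus $C(K)=L_\infty(\Sigma_0,\mu)$. Let $\Phi$ be as in the proof of Theorem \ref{t:main}. The functional $f\mapsto\int\Phi f\,d\mu$ is strictly positive and order continuous on $X$, so it is of the form $f\mapsto\int vf\,d\mu$ with $v>0$ almost everywhere. By \eqref{eq:module}, for $B\in\Sigma_0$ and $f\in X$ we have
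$$
\int_B\Phi f\,d\mu=\int\Phi(\chi_Bf)\,d\mu=\int_Bvf\,d\mu.
$$
Hence $\Phi f=\mathbb E(vf\mid\Sigma_0)$. This gives one inclusion and the equivalence of the norms. Conversely, if $f\in L_0(\mu)$ and $\mathbb E(v|f|\mid\Sigma_0)$ is bounded, then $\{g\in X:0\leq g\leq|f|\}$ is upwards directed and norm bounded. By Proposition \ref{p:nakano} it has an upper bound in $X$. By order density this upper bound dominates $|f|$, so $f\in X$.

$(2)\Rightarrow(1)$: By monotone convergence, $X$ is monotonically complete and the operator $\Phi f=\mathbb E(vf\mid\Sigma_0)$ is order continuous. It commutes with multiplication by $\chi_B$ for $B\in\Sigma_0$. Proposition \ref{p:criterion}, with $K$ the Stone space of the measure algebra of $\Sigma_0$, shows that $X$ is $1$-injective for an equivalent lattice norm.
\end{proof}

\end{document}
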